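\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\ENP}{\mathsf{E}^{\mathsf{NP}}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\NSUBEXP}{\mathsf{NSUBEXP}}
\newcommand{\Ppoly}{\mathsf{P}/\poly}
\newcommand{\NLpoly}{\mathsf{NL}/\poly}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\EquSLP}{\mathrm{EquSLP}}
\newcommand{\norm}[1]{\lVert #1\rVert}

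\title{Bootstrapping Identity Tests to Boolean Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kabanets and Impagliazzo showed that derandomizing polynomial identity testing
(PIT) yields either a Boolean lower bound for $\NEXP$ or an algebraic lower bound
for the permanent. We show that, for Boolean formulas and branching programs, the
algebraic alternative can be dropped.
\begin{itemize}
\item Suppose that, for some constants $k\ge2$ and $\epsilon>0$, the $k$-variate
algebraic formulas of size $s$ over $\Q$ have explicit hitting sets of size
$s^{k-\epsilon}$, or a whitebox identity test running in time $s^{k-\epsilon}$.
Then $\NEXP$ is not in non-uniform $\NC^1$, $\NP$ does not have Boolean formulas of
any fixed polynomial size, and $\ENP$ requires Boolean formulas of size
$2^{\Omega(n)}$. In particular, all three bounds follow from
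$\mathrm{PIT}\in\mathsf P$. The same holds with branching programs on both sides.
\item If PIT for integer circuits of unrestricted degree is in nondeterministic
subexponential time, then $\NEXP\not\subseteq\NLpoly$. The same conclusion follows
if $N!$ cannot be computed with $\poly(\log N)$ ring operations.
\end{itemize}
The hitting set hypothesis is that of the bootstrapping theorem of Kumar,
Saptharishi and Tengse. Our main tool is an adaptive form of Newton interpolation.
It computes a few-variate polynomial exactly, given small Boolean formulas for a
short sequence of truth tables.
\end{abstract}

\section{Introduction}

A Boolean computation only has to give the right answer on finitely many inputs,
whereas an algebraic computation has to produce a formal polynomial. Algebraic upper
bounds therefore tend to imply Boolean upper bounds~\cite{Bur00}. The converse is
much less clear, as Koiran and Perifel~\cite{KP11} discuss. Arithmetizing a Boolean
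formula gives a polynomial with the right values on a grid, but there is no control
over this polynomial anywhere else. In this paper we overcome this difficulty for
polynomials in few variables, and draw consequences for derandomization.

\subsection{Polynomial identity testing and lower bounds}

Polynomial identity testing (PIT) asks whether a given algebraic computation outputs
the zero polynomial. A \emph{whitebox} test reads the description of the computation.
A \emph{blackbox} test evaluates it on a \emph{hitting set}, that is, a set of points
on which no nonzero member of the class vanishes identically.

Explicit hitting sets give explicit hard polynomials~\cite{HS80,Agr05}. For whitebox
tests, Kabanets and Impagliazzo~\cite{KI04} proved that if PIT for integer circuits
is in $\NSUBEXP=\bigcap_{\delta>0}\NTIME[2^{n^\delta}]$, then either
$\NEXP\not\subseteq\Ppoly$ or the permanent has no algebraic circuits of polynomial
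size. This leaves open whether derandomizing PIT requires any \emph{Boolean} lower
bound.

Recent work has sharpened the question. Two preprints of November
2026~\cite{Cla26,OAI26} announce superpolynomial lower bounds for the permanent, so
that the conclusion of~\cite{KI04} holds through its algebraic branch.
Goel~\cite{Goe26}, whose account of these preprints we follow, derives from them a
deterministic test running in time $2^{s^{o(1)}}$ for integer circuits whose
description, degree and coefficient lengths are at most $s$. One might now hope that
progress on algebraic lower bounds will bring PIT all the way to polynomial time,
with no Boolean breakthrough along the way. We show that this cannot happen. Our
proofs do not use these preprints.

\subsection{Bootstrapping}

Building on Agrawal, Ghosh and Saxena~\cite{AGS19}, Kumar, Saptharishi and
Tengse~\cite{KST23} showed that a small saving in constantly many variables goes a
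long way. Explicit hitting sets of size $s^{k-\epsilon}$ for $k$-variate formulas,
algebraic branching programs (ABPs) or circuits yield hitting sets of size
$s^{\exp(\exp(O(\log^*s)))}$ for the same model in $s$ variables. For circuits in
characteristic zero, Guo, Kumar, Saptharishi and Solomon~\cite{GKSS22} reached
polynomial size. Following Jansen and Santhanam~\cite{JS12}, it is also noted
in~\cite{KST23} that the hypothesis follows from a Boolean hardness assumption and
the Generalized Riemann Hypothesis. Our main theorem goes in the opposite direction.

Throughout, $(\cB,\cA)$ denotes one of the two pairs
\[
 (\text{Boolean formulas, algebraic formulas}),\qquad
 (\text{Boolean branching programs, ABPs}).
\]
We write $\cB[s(n)]$ for the languages with $\cB$-computations of size $O(s(n))$. Our
branching programs may be nondeterministic as long as they are unambiguous, so
$\cB[\poly]$ is non-uniform $\NC^1$ for the first pair and $\NLpoly$ for the second.
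Algebraic computations are over $\Q$. The \emph{length} of a computation is the
number of bits in its description, constants included.

\begin{theorem}[From slightly non-trivial PIT to Boolean lower bounds]\label{thm:main}
Let $k\ge2$ and $\epsilon>0$ be constants. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] For all large $s$, one can compute in time $\poly(s)$ a hitting set
$H_s\subseteq\Q^k$ of size at most $s^{k-\epsilon}$ for the $k$-variate
$\cA$-computations of size at most $s$.
\item[(b)] The $k$-variate $\cA$-computations of the zero polynomial can be
recognized in nondeterministic time $O(s^{k-\epsilon})$, where $s$ is the length of
the input.
\end{enumerate}
Then all of the following hold.
\begin{enumerate}
\item[(B1)] $\NP\not\subseteq\cB[n^c]$ for every constant $c$.
\item[(B2)] $\NEXP\not\subseteq\cB[\poly]$.
\item[(B3)] $\ENP\not\subseteq\cB[2^{\delta n}]$ for some $\delta>0$.
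\end{enumerate}
\end{theorem}

To our knowledge, each of (B1)--(B3) is open even for formulas. A test that runs in
time $O(s^c)$ satisfies (b) for every $k>c$, so we get the following.

\begin{corollary}
If PIT for algebraic formulas over $\Q$ is in $\mathsf P$, or even in $\NP$, then
$\NEXP$ is not in non-uniform $\NC^1$, and $\NP$ does not have Boolean formulas of
any fixed polynomial size.
\end{corollary}

For (B2), a much slower test is enough.

\begin{theorem}[Quasipolynomial tests]\label{thm:quasi}
If the $\cA$-computations of the zero polynomial can be recognized in
nondeterministic time $s^{o(\log s/\log\log s)}$, where $s$ is the length of the
input, then $\NEXP\not\subseteq\cB[\poly]$.
\end{theorem}

The generator of~\cite{KI04} turns an explicit multilinear family of circuit
complexity $2^{\Omega(n)}$ into a test running in time $s^{O(\log s)}$. The last open
problem of~\cite{KST23} asks for a faster test from such hardness. By
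Theorem~\ref{thm:quasi}, improving the exponent by a factor $\omega(\log\log s)$ would
show that this algebraic hardness implies $\NEXP\not\subseteq\NLpoly$.

Our last theorem has the same hypothesis as that of Kabanets and Impagliazzo. A
\emph{straight-line program} computes an integer from the constant $1$ using
$+,-,\times$. Let $\tau(X)$ be the least number of operations needed for $X$, and let
$\EquSLP$ be the set of programs that compute $0$. This is the variable-free case of
PIT for integer circuits with no degree bound.

\begin{theorem}[Unrestricted degree]\label{thm:slp}
Each of the following implies $\NEXP\not\subseteq\NLpoly$.
\begin{enumerate}
\item[(a)] $\tau(N!)$ is not bounded by a polynomial in $\log N$.
\item[(b)] $\EquSLP\in\NSUBEXP$.
\end{enumerate}
\end{theorem}

Hypothesis (a) is a weak form of the factorial hypothesis of Shub and
Smale~\cite{SS95}. B\"urgisser~\cite{Bur09} showed that it implies a lower bound for
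constant-free circuits for the permanent. Part (b) shows that extending the test
of~\cite{Goe26} to all integer circuits requires a new Boolean lower bound.

\subsection{Proof overview}

We assume that one of the Boolean lower bounds fails, and show that every explicit
few-variate polynomial is then easy. Consider a univariate $f$ of degree less than
$D$, and suppose that every truth table we meet has a Boolean formula of size $r$.

\begin{itemize}
\item \textbf{Matching values on an interval.} On an interval $I$ of integers, each
binary digit of $x$ is a polynomial in $x$ of degree less than $|I|$. Substitute these
polynomials into an arithmetized formula. This matches any prescribed values on $I$
by an easy polynomial of degree about $r|I|$. If $I$ has $D$ points, then the degree
is too large by a factor $r$, and the result need not be $f$.

\item \textbf{Keeping the degree below $D$.} So we match $f$ only on the first $D/r$
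points. The error has degree less than $D$, and it is divisible by the polynomial
that vanishes on those points. The quotient has degree less than $D(1-1/r)$, and we
treat it as the new target. After $O(r\log D)$ rounds nothing is left, and we have
computed $f$ \emph{exactly}. In $K$ variables this takes $O(r\log D)^K$ rounds. For
small $r$, this is far below the number $D^K$ of coefficients.

\item \textbf{Finding the formulas.} Each truth table depends on the formulas chosen
earlier. A nondeterministic verifier can check the whole history, so the easy witness
lemmas of~\cite{IKW02,MW20} bound the size of the next formula. The bound is the same
in every round.
\end{itemize}

This contradicts the hardness given by a hitting set. For a whitebox test, we apply
the interpolation to polynomials that certify a nondeterministic computation. The
certificates become short, the test checks them quickly, and the nondeterministic
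time hierarchy is violated. For Theorem~\ref{thm:slp}, primes replace interpolation
points and bit length replaces degree.

\paragraph{Relation to earlier work.}
The closest result we know with a purely Boolean conclusion is due to
Williams~\cite{Wil16}. He derives lower bounds for $\ENP$ from a \emph{subquadratic}
identity test for univariate circuits. That argument needs this specific exponent,
and does not apply to an arbitrary polynomial-time test. Chukhin, Gajulapalli,
Golovnev and Mihajlin~\cite{CGGM26} and Sheshadri~\cite{She26} use fast tests for
low-degree circuits to prove unconditional alternatives between a Boolean and an
algebraic lower bound.

The use of easy witnesses and a time hierarchy is the method of Impagliazzo, Kabanets
and Wigderson~\cite{IKW02} and Williams~\cite{Wil13}, and guessing a computation for
every gate of a circuit is from~\cite{Wil14}. The certificate of vanishing on a grid
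is standard in probabilistically checkable proofs~\cite{BS08}. We borrow the word
``student'' from the student--teacher computations of~\cite{KPS90}; repeated
compression with an $\NP$ oracle also appears in Korten's work~\cite{Kor21}. The proof
of Theorem~\ref{thm:slp}(b) ends as in~\cite{KI04}, and reads the permanent off the
digits of an integer as in~\cite{ABKM09}. The new ingredients are the two
interpolation lemmas, Lemmas~\ref{lem:interp} and~\ref{lem:integer}.

\paragraph{The strength of the conclusions.}
Our theorems are implications; we prove no unconditional Boolean lower bound. They
also stop short of general Boolean circuits, because the number of rounds grows with
the degree of the arithmetization. Finally, the interpolation costs at least $r^K$.
This is why it does not turn lower bounds for the permanent into Boolean ones.

\section{Preliminaries}

\subsection*{Notation}
\begin{itemize}
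\item Logarithms are to base $2$. Nondeterministic time is measured on multitape
Turing machines.
\item $\norm f$ is the sum of the absolute values of the coefficients of $f$. It is
subadditive and submultiplicative. The \emph{individual degree} of $f$ is its largest
degree in one variable.
\item A \emph{table} is the truth table of a function $\{0,1\}^\nu\to\{0,1\}$.
Integer arguments are written in binary, and unspecified entries are $0$.
\end{itemize}

\subsection{Models of computation}

An \emph{algebraic formula} is a binary tree of $+$ and $\times$ gates whose leaves
are labeled by variables or rational numbers. An \emph{ABP} is a directed acyclic
graph with a source and a sink, whose edges have such labels. It computes the sum,
over all source--sink paths, of the product of the labels. The \emph{size} is the
number of leaves or edges. Size bounds the degree, and length bounds the size. The
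\emph{formal degree} in $x_i$ is the largest number of labels $x_i$ in a term of the
expansion, before any cancellation. It can be computed in polynomial time.

A \emph{Boolean formula} has binary AND gates, NOT gates, and leaves labeled by
variables or by $0,1$. Its \emph{arithmetization} replaces AND by multiplication and
NOT by $u\mapsto1-u$. A \emph{Boolean branching program} is a graph as above with
edge labels $z_i$, $1-z_i$ or $1$. Its arithmetization is the sum over its paths,
written as an ABP. It computes a Boolean function if this sum agrees with the
function on all Boolean inputs. Deterministic branching programs are a special case,
and polynomial size corresponds to $\NLpoly$ by the theorem of Reinhardt and
Allender~\cite{RA00}.

The \emph{cost} of a $\cB$-computation is the length of its arithmetization. It is
bounded by a fixed polynomial in the size and the number of inputs. We use the same
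letter for a $\cB$-computation and its arithmetization.

\begin{observation}\label{obs:height}
Let $\Phi$ be an $\cA$-computation of length at most $r$, and let $1\le N\le H$ be
integers. Let $q$ be $N^r$ times the product of the denominators in $\Phi$, so that
$q\le(2H)^r$. Let $h_1,h_2,\ldots$ be polynomials such that each $Nh_i$ has integer
coefficients and norm at most $H$. Then $q\,\Phi(h_1,h_2,\ldots)$ has integer
coefficients and norm at most $(4H)^r$.
\end{observation}
\begin{proof}
Expand $\Phi$ into at most $2^r$ terms, each the product of the labels of a set of
distinct leaves or edges. After multiplication by all the denominators, the constant
of a term is an integer of absolute value at most $2^r$. Also, $N^r$ times a product
of at most $r$ of the $h_i$ has integer coefficients and norm at most $H^r$.
\end{proof}

For an interval $I\subseteq\{0,\ldots,D-1\}$, the \emph{digit polynomial}
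$\beta_{I,c}$ is the polynomial of degree less than $|I|$ whose value at each $a\in I$
is the $c$-th binary digit of $a$. We write $\beta_I$ for the tuple of these
polynomials, for $0\le c<\lceil\log D\rceil$.

\begin{observation}\label{obs:digits}
The polynomial $D!\,\beta_{I,c}$ has integer coefficients and norm at most $D^{2D}$.
An $\cA$-computation of $\beta_{I,c}$ of formal degree less than $|I|$ can be
constructed in time $\poly(D)$.
\end{observation}
\begin{proof}
Use Lagrange's formula. Each denominator has the form $\pm j!\,(|I|-1-j)!$, which
divides $D!$. There are at most $D$ terms, and each numerator has norm at most
$D^{D-1}$. The computation is Horner's rule.
\end{proof}

\subsection{Nondeterministic time and easy witnesses}

A \emph{time bound} will mean $T(n)=n^a$ for an integer $a\ge2$, or $T(n)=2^n$. By the
nondeterministic time hierarchy~\cite{SFM78,Zak83},
$\NTIME[T]\not\subseteq\NTIME[T^{1-\gamma}]$ for every $\gamma>0$. We also need the
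efficient Cook--Levin theorem, in the following padded form.

\begin{theorem}[\cite{Tou01,FLMV05}; see also~\cite{Wil14}]\label{thm:cook}
Let $T$ be a time bound and $L\in\NTIME[T]$. Given an input $x$ of sufficiently large
length $n$, one can construct in time $n^{O(1)}$ a Boolean circuit $C_x$ with
$\nu\le\log T+O(\log\log T)$ inputs and the following property. The outputs $C_x(i)$,
for $i\in\{0,1\}^\nu$, describe the clauses of a 3-CNF $\varphi_x$ whose variables are
indexed by $\{0,1\}^\nu$, and $\varphi_x$ is satisfiable if and only if $x\in L$. The
implied constants are absolute.
\end{theorem}

A \emph{verifier} is a deterministic algorithm $V(x,y)$ whose running time is bounded
in terms of $|x|$. If it accepts, then $y$ is a \emph{witness} for $x$, and $x$ is
\emph{accepted}. A circuit \emph{encodes} $y$ if it maps each $i$ to the $i$-th bit
of $y$.

\begin{theorem}[Easy witness lemmas]\label{thm:ewl}\leavevmode
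\begin{enumerate}
\item \emph{(Murray and Williams~\cite{MW20}.)} For every $c$ there is a $c'$ with the
following property. If $\NP$ has Boolean circuits of size $O(n^c)$, then for every
polynomial-time verifier, every accepted input of sufficiently large length $n$ has a
witness encoded by a circuit of size $n^{c'}$.
\item \emph{(Impagliazzo, Kabanets and Wigderson~\cite{IKW02}; see~\cite{Wil13}.)} If
$\NEXP\subseteq\Ppoly$, then for every verifier running in time $2^{\poly(n)}$, every
accepted input has a witness encoded by a circuit of size $\poly(n)$.
\end{enumerate}
\end{theorem}

We need a version in which the tables are chosen adaptively.

\begin{definition}[Students]
A \emph{student} is a deterministic algorithm that has an integer $r$ among its inputs
and may ask queries. A \emph{query} is a table. A \emph{reply} is a $\cB$-computation
of that table of cost at most $r$. Later queries may depend on earlier replies. A run
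is \emph{complete} if every query in it receives a reply.
\end{definition}

\begin{lemma}[Easy replies]\label{lem:replies}\leavevmode
\begin{enumerate}
\item Suppose that one of (B1)--(B3) fails, and let $0<\eta<1$. There is a time bound
$T$, with $n\le T(n)^\eta$ for large $n$, that has the following property. Let $V$ be
a verifier and $S(x,y,r)$ a student, both stopped after $T(n)^{O(1)}$ steps, where
$n=|x|$. Put $r=\lceil T(n)^\eta\rceil$. Then every sufficiently long accepted input
$x$ has a witness $y$ for which $S(x,y,r)$ has a complete run.
\item Suppose that (B2) fails, and let $V$ and $S$ be stopped after $2^{\poly(n)}$
steps. Then the same conclusion holds with $r=r(n)$, for some polynomial $r$ that
depends on $V$ and $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U=U(n)$ be the common clock. We may assume $U\ge T$ in the first part and
$U\ge2^n$ in the second. Define a verifier $V'$ for inputs $(x,r,j)$, where
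$r,j\le U$ are written in binary. Its witnesses have a fixed length $U^{O(1)}$, which
is a power of two. It accepts if both of the following hold.
\begin{itemize}
\item The second half of the witness contains a $V$-witness $y$ for $x$, and replies
to the first $j$ queries of $S(x,y,r)$, or to all of them if there are fewer.
\item The first half begins with query number $j+1$, if there is one.
\end{itemize}
A reply is checked by evaluating it on the whole table, so $V'$ runs in time
$U^{O(1)}$. Its input has length $O(n)$ in the first part and $\poly(n)$ in the second.

Suppose that every accepted input $(x,r,j)$ has a witness encoded by a
$\cB$-computation of size at most $w(n)$. By fixing high-order address bits we get a
$\cB$-computation of the query contained in that witness. Its cost is at most
$\rho(n)=(w(n)+\log U)^{O(1)}$, with an absolute exponent. Now let $\rho(n)\le r\le U$,
and let $x$ be accepted by $V$. Then $(x,r,0)$ is accepted by $V'$. If $(x,r,j)$ is
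accepted and $j<U$, take such an encoded witness. Its pending query, if any, has a
reply. Appending this reply gives a witness for $(x,r,j+1)$. By induction $(x,r,U)$ is
accepted, and a witness for it contains a complete run. It remains to bound $w$.

\begin{description}
\item[If (B1) fails.] Say $\NP\subseteq\cB[n^c]$. Then $\NP$ has circuits of size
$n^{O(c)}$. For any $T=n^a$, the verifier $V'$ runs in polynomial time, so
Theorem~\ref{thm:ewl}(1) applies. Circuit evaluation is in $\mathsf P$, and hence in
$\cB[n^c]$. Hardwiring the description of the witness circuit therefore turns it into
a $\cB$-computation. Thus $\rho(n)\le n^{c''}$ for large $n$, where $c''\ge1$ depends
only on $c$, and not on $a$, $V$ or $S$. Take $a\ge c''/\eta$.

\item[If (B2) fails.] The same argument with Theorem~\ref{thm:ewl}(2) gives
$\rho(n)=\poly(n)$. This proves the second part, and the first part with $T=2^n$.

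\item[If (B3) fails.] Take $T=2^n$. The bits of the lexicographically first
$V'$-witness form a language in $\ENP$, on inputs of length $O(n)$. So
$w(n)\le2^{\delta n}$ for every $\delta>0$ and all large $n$, and hence
$\rho(n)\le2^{\eta n}$.\qedhere
\end{description}
\end{proof}

In each application we choose the clock so that it is not reached for the value of $r$
given by the lemma.

\section{Bootstrapping to Boolean Lower Bounds}

Theorem~\ref{thm:main} rests on two lemmas. The first is the interpolation described
in the overview.

\begin{lemma}[Exact interpolation from Boolean computations]\label{lem:interp}
There are an absolute constant $c_0$ and a student with the following behavior. The
input consists of integers $K,B\ge1$ and $D,r\ge2$, and the coefficients of a
polynomial $f\in\Z[x_1,\ldots,x_K]$ of individual degree less than $D$ with
$\norm f\le2^B$. The student runs in time $(B(rD)^K)^{O(1)}$. Every complete run
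outputs an $\cA$-computation of $f$ that has formal degree less than $D$ in each
variable and length at most
\[
 \bigl(B\cdot D\cdot(2r\log D)^K\bigr)^{c_0}.
\]
\end{lemma}

It is important that the exponent of $D$ here does not grow with $K$. The second lemma
uses this to compress a nondeterministic computation into one identity.

\begin{lemma}[A computation as a single identity]\label{lem:identity}
There is an absolute constant $c_1$ with the following property. Let $T$ be a time
bound and $L\in\NTIME[T]$. There are a nondeterministic procedure $\mathcal N$, a
verifier $V$ for $L$ and a student $S$ such that the following hold for all inputs $x$
of sufficiently large length $n$, all $1\le K\le n$ and all $r\ge2$.
\begin{enumerate}
\item On input $(x,K,r)$, the procedure $\mathcal N$ runs in time
$\sigma=\bigl(T^{1/K}(rn)^K\bigr)^{c_1}$. It either rejects, or outputs an integer
$\Delta\le T^{1/K}(rn)^{c_1}$ and a $K$-variate $\cA$-computation $E$ of formal degree
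less than $\Delta$ in each variable.
\item If some output $E$ computes the zero polynomial, then $x\in L$.
\item $V$ runs in time $T^{O(1)}$, and $S$ runs in time $(T(rn)^K)^{O(1)}$. If $y$ is
a witness for $x$ and $S(x,y,K,r)$ has a complete run, then some output $E$ computes
the zero polynomial.
\end{enumerate}
\end{lemma}

We prove both lemmas in Section~\ref{sec:lemmas}, after deriving the main theorem. Its
blackbox case follows from a statement about hard polynomials.

\begin{proposition}[Algebraic hardness implies Boolean hardness]\label{prop:hard}
Let $k\ge1$ and $0<\epsilon<1$ be constants. Let $f_d\in\Z[x_1,\ldots,x_k]$ have
individual degree less than $d$, and let its coefficients be computable in time
$\poly(d)$. Suppose that, for infinitely many $d$, the polynomial $f_d$ needs
$\cA$-computations of size at least $d^{1+\epsilon}$, or algebraic circuits of size at
least $d^\epsilon$. Then (B1)--(B3) hold.
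\end{proposition}
\begin{proof}
Suppose that one of them fails. Fix an integer $b\ge1$ such that the coefficients of
$f_d$ have at most $d^b$ bits. Put
\[
 m=\lceil 8c_0b/\epsilon\rceil,\qquad K=(k+1)m,\qquad
 D=\lceil d^{b/m}\rceil,\qquad \eta=\frac{\epsilon}{8c_0K}.
\]
Expanding the coefficients in binary writes $f_d$ as a sum of distinct terms
$\pm2^{e_0}x_1^{e_1}\cdots x_k^{e_k}$, with all $e_i<D^m$. Write
$e_i=\sum_{l<m}e_{i,l}D^l$ in base $D$, and replace the term by
$\pm\prod_{i,l}z_{i,l}^{e_{i,l}}$. The result is a polynomial $F$ in $K$ variables,
of individual degree less than $D$, with $\norm F\le D^K$.

Let $T$ be given by Lemma~\ref{lem:replies}(1) for $\eta$. For large $d$, let $n$ be
least with $T(n)\ge d$. Then $T(n)\le2d$, and $d-1$ can be written as an $n$-bit
string $x$. Use the verifier that always accepts, and the student that computes $F$
from $x$ and then follows Lemma~\ref{lem:interp} with $B=K\lceil\log D\rceil$. This
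student runs in time $T^{O(1)}$, and it has a complete run with $r=O(d^\eta)$. Hence
$F$ has an $\cA$-computation of length at most
\[
 d^{\,c_0b/m+c_0K\eta+o(1)}\le d^{\epsilon/2}.
\]
To recover $f_d$, replace $z_{0,l}$ by the constant $2^{D^l}$. For $i\ge1$, replace
$z_{i,l}$ by $x_i^{D^l}$ if $D^l<d$. Otherwise $z_{i,l}$ does not occur in $F$, and we
replace it by $0$. This multiplies the size by at most $d$. In a circuit, repeated
squaring gives size $O(d^{\epsilon/2}+K\log d)$. Both bounds hold for all large $d$,
which contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\epsilon\le1/2$.

\emph{Hypothesis (a).} We use the argument of Heintz and Schnorr~\cite{HS80} and
Agrawal~\cite{Agr05}. For large $d$, put $s=\lfloor d^{1+\epsilon/k}\rfloor$. Then
$|H_s|\le d^{k-\epsilon^2/k}<d^k$. Solving a homogeneous linear system gives, in time
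$\poly(d)$, a nonzero $f_d\in\Z[x_1,\ldots,x_k]$ of individual degree less than $d$
that vanishes on $H_s$. It has no $\cA$-computation of size at most $s$. So
Proposition~\ref{prop:hard} applies.

\emph{Hypothesis (b).} Suppose that one of (B1)--(B3) fails. Choose an integer $m$,
put $K=km$, and then choose $\eta>0$, so that
\[
 \frac{2c_1}{K}\le\frac{\epsilon}{4k^2}
 \qquad\text{and}\qquad
 9c_1K\eta\le\frac{\epsilon}{4k^2}.
\]
Let $T$ and $r=\lceil T^\eta\rceil$ be given by Lemma~\ref{lem:replies}(1). Then
$rn\le T^{3\eta}$ for large $n$. Let $L\in\NTIME[T]$, and apply
Lemma~\ref{lem:identity}. Its verifier and student run in time $T^{O(1)}$. By the two
lemmas, a sufficiently long $x$ is in $L$ if and only if some output $E$ of
$\mathcal N(x,K,r)$ computes the zero polynomial.

To test this, rename the variables of $E$ as $z_{i,l}$, for $1\le i\le k$ and
$0\le l<m$, and substitute $z_{i,l}\mapsto y_i^{\Delta^l}$. Since $E$ has individual
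degree less than $\Delta$, the result is zero if and only if $E$ is. Each occurrence of
a variable becomes a product of at most $\Delta^{m-1}$ factors. So for large $n$ the
result is a $k$-variate $\cA$-computation of length at most $s=\Delta^m\sigma^2$, and
it can be written down in time $s^{1+o(1)}$. Moreover,
\[
 \frac{\log s}{\log T}
 \le\frac1k+3c_1m\eta+2c_1\Bigl(\frac1K+3K\eta\Bigr)
 \le\frac1k+\frac{\epsilon}{2k^2}.
\]
Now run the assumed test. Since $k-\epsilon\ge3/2$, the total time is
$O(s^{k-\epsilon})$, and
\[
 s^{k-\epsilon}\le T^{(1+\epsilon/(2k))(1-\epsilon/k)}\le T^{1-\epsilon/(2k)}.
\]
Thus $\NTIME[T]\subseteq\NTIME[T^{1-\epsilon/(2k)}]$, which contradicts the
nondeterministic time hierarchy.
\end{proof}

\subsection{Proofs of the lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:interp}]
We build a polynomial $G$ of individual degree less than $D$ that agrees with $f$ on
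the grid $\{0,\ldots,D-1\}^K$. Any such $G$ equals $f$.

\begin{description}
\item[Dividing the grid:] Partition $\{0,\ldots,D-1\}$ into consecutive intervals
$I_1,\ldots,I_\ell$ from left to right. The interval $I_j$ starts at $\alpha_j$ and
has $\lceil(D-\alpha_j)/r\rceil$ elements. Thus
\begin{equation}\label{eq:room}
 \alpha_j+r\,(|I_j|-1)<D.
\end{equation}
Each interval covers at least a $1/r$ fraction of the remaining points. Hence
$\ell\le r\ln D+1\le2r\log D$. For $J=(j_1,\ldots,j_K)\in\{1,\ldots,\ell\}^K$, define
the box $I_J=I_{j_1}\times\cdots\times I_{j_K}$ and the polynomial
\[
 M_J=\prod_{i=1}^K\ \prod_{0\le u<\alpha_{j_i}}(x_i-u).
\]
If $J'$ precedes $J$ lexicographically, then $j'_i<j_i$ for some $i$, so $M_J$
vanishes on $I_{J'}$. For $a\in I_J$, the value
$M_J(a)=\prod_i a_i!/(a_i-\alpha_{j_i})!$ is a positive divisor of $(D!)^K$. Also
$\norm{M_J}\le(D!)^K$.

\item[Correcting one box:] We process the boxes in lexicographic order. We maintain a
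polynomial $G$ and a positive integer $Q$ such that $R=Q\,(f-G)$ has integer
coefficients and vanishes on all the boxes processed so far. Initially $G=0$ and $Q=1$.

To process $J$, consider the integers
\[
 v(a)=(D!)^K\,R(a)/M_J(a)\qquad(a\in I_J).
\]
Let $\lambda\ge1$ be least with $|v(a)|<2^\lambda$ for all $a\in I_J$. The student
asks a single query. Its entry at $(e,b,a)$, for $e\in\{0,1\}$, $0\le b<\lambda$ and
$a\in I_J$, is $1$ exactly when $v(a)$ has sign $(-1)^e$ and the $b$-th binary digit
of $|v(a)|$ is $1$. Let $\Phi$ be the reply, and put
\[
 g_J=\sum_{e\in\{0,1\}}\ \sum_{0\le b<\lambda}(-1)^e\,2^b\,
 \Phi\bigl(e,b,\beta_{I_{j_1}}(x_1),\ldots,\beta_{I_{j_K}}(x_K)\bigr).
\]
Then $g_J(a)=v(a)$ for all $a\in I_J$. Let $q$ be given by
Observation~\ref{obs:height} for $\Phi$, with $N=D!$ and $H=D^{2D}$. By
Observation~\ref{obs:digits}, $qg_J$ has integer coefficients. Make the simultaneous
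update
\[
 G\leftarrow G+\frac{M_J\,g_J}{(D!)^K\,Q},\qquad
 Q\leftarrow q\,(D!)^K\,Q,\qquad
 R\leftarrow q\,\bigl((D!)^KR-M_J\,g_J\bigr).
\]
The identity $R=Q(f-G)$ is preserved, and $R$ still has integer coefficients. It
vanishes on $I_J$ by the choice of $v$, and on the earlier boxes because $M_J$ does.

\item[Bounding the degree:] The computation $\Phi$ has at most $r$ leaves or edges. So
$M_Jg_J$ has formal degree at most $\alpha_{j_i}+r(|I_{j_i}|-1)$ in $x_i$, which is
less than $D$ by~\eqref{eq:room}. Therefore $G$ and $R$ always have individual degree
less than $D$. After the last box, $G=f$.

\item[Bounding the length:] At each step,
$|v(a)|\le(D!)^KD^{KD}\norm R$. Hence
\[
 \lambda\le\log(1+\norm R)+O(KD\log D).
\]
Observation~\ref{obs:height} gives $q\le(2D^{2D})^r$ and
$\norm{qg_J}\le2^{\lambda+1}(4D^{2D})^r$. So one step increases each of
$\log(1+\norm R)$ and $\log Q$ by an \emph{additive} term $O((r+K)D\log D)$. Both
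quantities, and also $\lambda$, therefore stay below
\[
 B'=B+O\bigl(\ell^K(r+K)D\log D\bigr).
\]
The output is the sum of the $\ell^K$ terms added to $G$. Each term consists of a
rational constant with $O(B')$ bits, at most $KD$ linear factors, and at most $2B'$
weighted copies of $\Phi$ with digit polynomials substituted. The total length is
polynomial in $B$, $D$, $r$, $K$ and $\ell^K$. The last three are at most
$(2r\log D)^K$, which gives the stated bound.
\end{description}
Each query has $O(B'(2D)^K)$ entries. Every polynomial that the student expands has at
most $D^K$ coefficients, each of $\poly(B')$ bits. This gives the running time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:identity}]
Let $C_x$, $\nu$ and $\varphi_x$ be as in Theorem~\ref{thm:cook}. We may assume that
$C_x$ consists of binary NAND gates. For $l=1,2,3$, let its output gates
$u_{l,1},\ldots,u_{l,\nu}$ give the variable in the $l$-th literal, and let the output
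gate $e_l$ give the value that satisfies this literal. The verifier $V$ checks that
$y$ is a satisfying assignment of $\varphi_x$. All implied constants below are
absolute, once $n$ is large enough.

\begin{description}
\item[From satisfiability to vanishing on a cube:] The procedure $\mathcal N$ guesses
$\cB$-computations of cost at most $r$ on the inputs $z=(z_1,\ldots,z_\nu)$. There is
one, called $Y$, for the assignment, and one, called $\Phi_g$, for each NAND gate $g$.
For an input gate $g$, let $\Phi_g$ be its variable. Writing $g'$ and $g''$ for the
two inputs of $g$, it forms
\[
 \Psi(z)=\sum_{g\text{ a NAND gate}}\bigl(\Phi_g+\Phi_{g'}\Phi_{g''}-1\bigr)^2
 +\prod_{l=1}^3\bigl(Y(\Phi_{u_{l,1}},\ldots,\Phi_{u_{l,\nu}})-\Phi_{e_l}\bigr)^2.
\]
This is an $\cA$-computation of length at most $\ell=(rn)^{O(1)}$.

Suppose that $\Psi$ vanishes on $\{0,1\}^\nu$. Then so does each summand. By induction
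along $C_x$, each $\Phi_g$ computes the value of $g$. The last summand then shows that
every clause is satisfied if we set the variable $v$ to $1$ exactly when $Y(v)=1$. So
$x\in L$. Conversely, if $Y$ computes a satisfying assignment and each $\Phi_g$
computes its gate, then $\Psi$ vanishes on $\{0,1\}^\nu$.

\item[From the cube to an identity:] Put $t=\lceil\nu/K\rceil$, $d=2^t$, $D=\ell d$ and
$\Delta=2D$. Since $\log T\le n$, we have $\Delta\le T^{1/K}(rn)^{O(1)}$. Regard $\Psi$
as having $Kt$ inputs. Let $\beta$ be the tuple of the $t$ digit polynomials of the
interval $\{0,\ldots,d-1\}$. With new variables $x_1,\ldots,x_K$, put
\[
 P=\Psi\bigl(\beta(x_1),\ldots,\beta(x_K)\bigr),\qquad
 Z(X)=\prod_{0\le u<d}(X-u).
\]
The formal degree of $P$ in each variable is at most $\ell(d-1)<D$. Moreover, $P$
vanishes on $\{0,\ldots,d-1\}^K$ if and only if $\Psi$ vanishes on the cube.

Next, $\mathcal N$ guesses $\cA$-computations $Q_1,\ldots,Q_K$ in these variables. Each
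has length at most $\sigma_0=(T^{1/K}(rn)^K)^{c}$, where the absolute constant $c$ is
fixed below. It rejects unless their formal degrees are less than $D$ in each
variable. Otherwise it outputs $\Delta$ and
\[
 E=P-\sum_{i=1}^KZ(x_i)\,Q_i.
\]
This takes time polynomial in $\sigma_0$, which proves item~1 for a suitable $c_1$. If
$E$ is the zero polynomial, then $P$ vanishes on the grid. This proves item~2.

\item[The student:] Given a satisfying assignment $y$, the student first asks for the
table $y$ and for the table of each gate. It uses the replies as $Y$ and the $\Phi_g$.
Then $P$ vanishes on the grid. By Observations~\ref{obs:height} and~\ref{obs:digits},
there is a positive integer $q\le2^{\poly(D)}$ such that $qP$ has integer coefficients
and norm at most $2^{\poly(D)}$.

The student divides $qP$ successively by the monic polynomials
$Z(x_1),\ldots,Z(x_K)$. The final remainder has individual degree less than $d$ and
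vanishes on the grid, so it is zero. Thus
\[
 qP=\sum_{i=1}^KZ(x_i)\,F_i,
\]
where the $F_i$ have integer coefficients and individual degree less than $D$. There
are at most $KD$ elimination steps, each of which removes the top power of one
variable. Each step multiplies the norm of the remainder by at most $\norm Z=d!$. So
$\norm{F_i}\le2^B$ with $B=\poly(K,D)$.

The student now follows Lemma~\ref{lem:interp} for each $F_i$, and multiplies the
results by $1/q$. A complete run yields computations $Q_i$ of formal degree less than
$D$ in each variable for which $E$ is zero. Since $\log D\le(rn)^{O(1)}$, their length
is
\[
 \bigl(B\cdot D\cdot(2r\log D)^K\bigr)^{O(1)}
 =\bigl(T^{1/K}(rn)^K\bigr)^{O(1)}.
\]
This fixes $c$. The student runs in time $(B(rD)^K)^{O(1)}=(T(rn)^K)^{O(1)}$, which
proves item~3.\qedhere
\end{description}
\end{proof}

\section{Finer analysis: slower identity tests}

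We now trade the three conclusions for the single conclusion (B2), under weaker
assumptions on the running time. If (B2) fails, then the replies have cost
polylogarithmic in the size of the tables. This lets us use more variables in the
interpolation, and it lets us interpolate over the integers at polylogarithmic cost.

\subsection{A growing number of variables}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Suppose that (B2) fails, and let $L\in\NTIME[2^n]$. Apply Lemma~\ref{lem:identity}
with $T=2^n$ and $K=\lceil\sqrt{n/\log n}\,\rceil$. Stop the verifier and the student
after $2^{n^2}$ steps, and let $r=\poly(n)$ be given by Lemma~\ref{lem:replies}(2).
For this $r$ they run in time $2^{O(n)}$, so the clock is not reached.

A sufficiently long $x$ is therefore in $L$ if and only if some output $E$ of
$\mathcal N(x,K,r)$ computes the zero polynomial. The length of $E$ is at most
$\sigma$, and
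\[
 \log\sigma=O(n/K+K\log n)=O\bigl(\sqrt{n\log n}\bigr).
\]
The assumed test takes time $2^{o(\log^2\sigma/\log\log\sigma)}=2^{o(n)}$. So
$\NTIME[2^n]\subseteq\NTIME[2^{n/2}]$, a contradiction.
\end{proof}

\subsection{Circuits of unrestricted degree}

In this subsection $\cB$ is the model of branching programs. In
Lemma~\ref{lem:interp} we could afford to write down the digit polynomials and the
vanishing polynomials. Their integer analogues are exponentially long. We compute them
by the same procedure that uses them, from shorter ones.

\begin{lemma}[Exact interpolation over the integers]\label{lem:integer}
There is a student with the following behavior. The input consists of integers
$n,r\ge2$ and an integer $X$ with $|X|<2^{2^n}$. The student runs in time
$(r2^n)^{O(1)}$. Every complete run outputs a straight-line program for $X$ with
$O(n^4r^2)$ operations.
\end{lemma}
\begin{proof}
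Let $p_0<p_1<\cdots$ be the primes. For $j\ge1$ put $M_j=\prod_{i<2^j}p_i$. Then
$M_j\ge\max(6,2^{2^j})$. Chebyshev's estimates give $\log M_j=\Theta(j2^j)$, so
$\log M_{j+1}\le C\log M_j$ for an absolute constant $C$. For $0\le c<j$, the Chinese
remainder theorem gives an integer $E_{j,c}$ with $0\le E_{j,c}<M_j$ and
\[
 E_{j,c}\equiv(\text{the $c$-th binary digit of $i$})\pmod{p_i}
 \qquad\text{for all }i<2^j.
\]
Call $M_j,E_{j,0},\ldots,E_{j,j-1}$ the \emph{auxiliary numbers of level $j$}.

\begin{description}
\item[One step:] Let $Y$ be an integer with $6^{4r}\le|Y|\le M_n$. Let $j$ be largest
with $M_j^{4r}\le|Y|$, and write $M=M_j$. Let $\lambda=O(n)$ be the bit length of the
largest prime factor of $M$. The student asks for the table whose entry at $(b,i)$,
for $b<\lambda$ and $i<2^j$, is the $b$-th binary digit of $Y\bmod p_i$. Let $\Phi$ be
the reply, and put
\[
 g=\sum_{0\le b<\lambda}2^b\,\Phi(b,E_{j,0},\ldots,E_{j,j-1}).
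\]
Since $\Phi$ has integer coefficients, $g\equiv Y\pmod{p_i}$ for all $i<2^j$. Hence
\[
 Y=g+M\,Y'
\]
for an integer $Y'$. The branching program has at most $r$ edges, so it can be
evaluated with $O(r)$ ring operations. Thus $Y$ is obtained from $Y'$ and the auxiliary
numbers of level $j$ with $O(nr)$ operations.

\item[Progress:] Each edge label evaluates to an integer of absolute value at most $M$,
and distinct paths have distinct sets of edges. So each value of $\Phi$ above has
absolute value at most $(1+M)^r$. Since $2^\lambda\le2M$, we get
\[
 |g|\le2M(1+M)^r\le M^{4r}\le|Y|,
 \qquad\text{and therefore}\qquad
 |Y'|\le\frac{2|Y|}{M}\le\frac{|Y|}{\sqrt M}.
\]
By the maximality of $j$, we have $\log|Y|<4r\log M_{j+1}\le4Cr\log M$. Hence
\[
 |Y'|\le|Y|^{1-1/(8Cr)}.
\]
Repeat the step with $Y'$ in place of $Y$. Since $\log\log M_n=O(n)$, after $O(rn)$
steps we reach an integer of absolute value less than $6^{4r}$. This integer is
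computed from its binary expansion with $O(r)$ operations. So every integer $Y$ with
$|Y|\le M_n$ is computed with $O(n^2r^2)$ operations, given the auxiliary numbers of
the levels $j$ with $M_j<|Y|$.

\item[Computing the auxiliary numbers:] An auxiliary number of level $j$ is at most
$M_j$, so it needs only levels below $j$. The student computes the auxiliary numbers of
the levels $1,2,\ldots,n$ in this order, each of them once, and then computes $X$.
These are $O(n^2)$ integers, for a total of $O(n^4r^2)$ operations.
\end{description}
All the integers and tables involved have $(r2^n)^{O(1)}$ bits, which gives the running
time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slp}]
Suppose that $\NEXP\subseteq\NLpoly$, so that (B2) fails. We refute both hypotheses.

\emph{Part (a).} Let $N$ be an $n$-bit integer. Then $N!<2^{2^{2n}}$. Use the verifier
that always accepts, and the student that computes $N!$ and then follows
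Lemma~\ref{lem:integer}. By Lemma~\ref{lem:replies}(2), it has a complete run with
$r=\poly(n)$. So $\tau(N!)\le\poly(\log N)$.

\emph{Part (b).} We first show that the value of the permanent has short certificates
that can be checked with two $\EquSLP$ tests. For $A\in\{0,1\}^{n\times n}$, put
\[
 u_A(y)=\prod_{i=1}^n\ \sum_{j=1}^nA_{ij}\,y^{2^{j-1}},\qquad
 e=2^n-1,\qquad W=2^{n^2+1}.
\]
A sum of $n$ powers of two equals $e$ only if they are $1,2,\ldots,2^{n-1}$ in some
order. So the coefficient of $y^e$ in $u_A$ is the permanent of $A$. All the
coefficients lie between $0$ and $n^n<W$. The permanent is therefore the digit in
position $e$ of the integer $u_A(W)$, written in base $W$. By Lagrange's four-square
theorem, an integer $0\le\pi<W$ equals the permanent of $A$ if and only if there are
integers $X_0,\ldots,X_8$ with
\begin{equation}\label{eq:perm}
 u_A(W)=W^{e+1}X_0+W^e\pi+\sum_{i=1}^4X_i^2,\qquad
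 \sum_{i=1}^8X_i^2=W^e-1.
\end{equation}
These integers have $2^{O(n)}$ bits. Use the verifier that checks~\eqref{eq:perm} on
input $(A,\pi)$, and the student that applies Lemma~\ref{lem:integer} to the nine
integers in the witness. By Lemma~\ref{lem:replies}(2), whenever $\pi$ is correct there
is a solution in which every $X_i$ has a straight-line program of length $\poly(n)$.
Repeated squaring gives such programs for $u_A(W)$, $W^e$ and $W^{e+1}$. So we can guess
$\pi$ and the nine programs, and check~\eqref{eq:perm} with two instances of $\EquSLP$
of polynomial length.

Now suppose that $\EquSLP\in\NSUBEXP$. Then, for every $\delta>0$, the permanent of an
$n\times n$ zero-one matrix can be guessed and verified in time $O(2^{n^\delta})$. Since
$\NEXP\subseteq\Ppoly$, we have $\NEXP=\mathsf{MA}$~\cite{IKW02}. By the theorems of
Toda~\cite{Tod91} and Valiant~\cite{Val79}, every language in $\mathsf{MA}$ is decided in
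polynomial time with an oracle for the zero-one permanent. Guess and verify every oracle
answer, with $\delta$ small enough for the language at hand. This gives
$\NEXP\subseteq\NTIME[2^{n/2}]$, which contradicts the nondeterministic time hierarchy.
\end{proof}

\section{Open problems}

\begin{itemize}
\item Does $\EquSLP\in\mathsf P$ imply $\NEXP\not\subseteq\Ppoly$? It would suffice to
prove Lemma~\ref{lem:integer} for replies that are general circuits. Our proof removes
a fraction of the bits that is inversely proportional to the degree of the reply, and
for a circuit this fraction can be exponentially small.

\item Can $\ENP$ be replaced by $\mathsf E$ in Theorem~\ref{thm:main}(a)? Algebraic
hitting sets would then give explicit pseudorandom generators for Boolean formulas. The
obstacle is that our queries depend on earlier replies.

\item Can the factor $\log\log s$ be removed from Theorem~\ref{thm:quasi}? It comes from
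the term $r^K$ in Lemma~\ref{lem:interp}. More ambitiously, a version of that lemma with
cost polynomial in $K$ and $D$ would turn a superpolynomial circuit lower bound for the
permanent into a proof that $\NEXP$ is not in non-uniform $\NC^1$.
\end{itemize}

\end{document}
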